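# On the Preimages Question for polarized endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Preimages Question asks whether the rational points on the iterated preimages of an invariant closed subscheme stabilize. We prove that, for a polarized endomorphism in any dimension, a failure produces a variety of general type with Zariski dense rational points. Hence the answer is positive for invariant curves, and the Bombieri–Lang conjecture implies a positive answer for all invariant subschemes. In particular, that conjecture implies dynamical cancellation on $\mathbb P^N$. The main step is an unconditional theorem on backward orbits of subvarieties.

## 1. Introduction

Let $K$ be a finitely generated field over $\mathbb Q$. Let $f\colon X\to X$ be a surjective endomorphism of a projective variety over $K$, and let $Y\subset X$ be an invariant closed subscheme. One expects the new components of $f^{-s}(Y)$ to become too complicated to carry new rational points. The precise problem was posed over number fields in [MMSZ23, Question 8.4(1)].

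**Question 1.1 (Preimages Question, PIQ).** Is $\big(f^{-s-1}(Y)\smallsetminus f^{-s}(Y)\big)(K)$ empty for all large $s$?

Bell, Matsuzawa and Satriano [BMS23] gave a positive answer for étale morphisms and for the diagonal in the square of a curve. Matsuzawa and Sano [MS23] treated $\dim Y=0$ and $X=\mathbb P^1\times\mathbb P^1$, and Zhong [Zho23] treated $(\mathbb P^1)^n$. These results rest on reduction modulo primes and $p$-adic analysis. Already on $\mathbb P^2$, no single completion can decide the question.

**Example 1.2.** The map $f(x,y)=(x+x^2,\,xy+y^2)$ extends to $\mathbb P^2$ and preserves $Y=\{y=0\}$. The curve $(x+y)\circ f^n=0$ is smooth at the origin, and its general point first enters $Y$ at time $n+1$. So PIQ fails over every completion of $\mathbb Q$.

We give a global argument for *polarized* endomorphisms, those with $f^*H\sim dH$ for an ample $H$ and some $d\ge2$. This covers all non-invertible surjective endomorphisms of $\mathbb P^N$.

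A *tower* is a sequence of geometrically integral subvarieties $Z_n\subset X$, defined over $K$, with $f(Z_{n+1})=Z_n$. A variety *has a general type quotient* if, over $\overline K$, it maps rationally and dominantly to a positive-dimensional variety of general type.

**Theorem A.** *Let $f$ be polarized and let $(Z_n)_{n\ge 0}$ be a tower. Suppose that an invariant closed subset contains $Z_0$ but not $Z_1$. Then $Z_n$ has a general type quotient for all large $n$.*

The Bombieri–Lang conjecture predicts that rational points are never Zariski dense on a positive-dimensional variety of general type.

**Theorem B.** *Let $f$ be polarized. If PIQ fails for $(X,f,Y)$, then there is a variety $V$ of general type over a finite extension $K'$ of $K$, with $2\le\dim V\le\dim Y$ and with $V(K')$ Zariski dense. In particular:*

1. *PIQ is true whenever $\dim Y\le1$.*
2. *The Bombieri–Lang conjecture implies PIQ for every $Y$.*

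**Corollary C.** *Assume the Bombieri–Lang conjecture, let $f$ be polarized, and fix $e\geq 1$. Then PIQ holds uniformly over all extensions $L/K$ of degree at most $e$. Moreover, there is $s_0$ such that for all such $L$ and all $x,x'\in X(L)$, the equality $f^s(x)=f^s(x')$ for some $s$ implies $f^{s_0}(x)=f^{s_0}(x')$.*

The proof needs a rigidity theorem. A *deck correspondence* is an irreducible component of $\{(x,x')\mid f^i(x)=f^i(x')\}$ for some $i$.

**Theorem D.** *Let $f$ be a polarized endomorphism of a normal complex projective variety $X$, and let $U\subset X$ be a dense Zariski open set. Suppose that infinitely many deck correspondences have normalizations that are étale over $U$ for the first projection. Then, after replacing $f$ with an iterate, there exist:*

- *a normal finite Galois cover $\pi\colon X'\to X$ and a lift $f'$ of $f$;*
- *a positive-dimensional semiabelian subgroup $G\subset\operatorname{Aut}(X')$, normalized by the Galois group;*
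- *an isogeny $\phi\colon G\to G$ with $f'(gx)=\phi(g)f'(x)$.*

**Remark 1.3.** Theorems A, B(1) and D are unconditional. We do not prove PIQ unconditionally when $\dim Y\geq2$, and we do not treat non-polarized maps. The field of definition matters in Theorem A: over $\overline{\mathbb Q}$, the lines $x=\zeta_{2^n}y$ form a backward orbit of the diagonal under $(x^2,y^2)$.

Here is the idea. In a minimal counterexample to Theorem A, the covers $Z_{n+i}\to Z_n$ are almost unramified. Pairs of points in their fibers sweep out deck correspondences of $X$, and a transversality theorem shows that infinitely many of these are étale over one open set. Theorem D then gives a group action, which contradicts minimality.

Several ideas are borrowed.

- The auxiliary function in Proposition 6.1 follows Yamanoi's argument for abelian varieties [Yam04].
- Passing to Galois closures follows Pakovich's work on the curves $A(x)=B(y)$ [Pak18].
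- Theorem D is a higher-dimensional relative of Levin's theorem on symmetries of Julia sets [Lev90], and it uses the inverse branches of Briend and Duval [BD99]. Group structures were obtained from commuting endomorphisms in [DS02, JSX26].
- Our use of recurrence is in the spirit of [Xie21]. The limit field in Section 6 is a globally valued field in the sense of Ben Yaacov and Hrushovski.
- The Wronskian arguments go back to Cartan and to Brownawell–Masser.

Genus growth for preimage curves in bifurcating families is proved by a different method in [JX26].

**Notation.**

1. We fix $k=\overline K\subset\mathbb C$ and put $N=\dim X$. We take $H$ very ample and compute degrees with it.
2. $C$ denotes a constant that may change from line to line, and $a_+=\max(a,0)$.
3. For divisors, $A\le A'$ means that $A'-A$ is effective, and $A\preceq A'$ that it is pseudo-effective.
4. *Siu's inequality* says that if $A,B$ are nef on an $r$-fold and $A^r>rA^{r-1}B$, then $A-B$ is big.

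**Organization of the paper.** Section 2 sets up a minimal counterexample. Section 3 proves Theorem D, and Section 4 shows that its conclusion cannot hold in that counterexample. Sections 5–7 study the ramification of the tower. Section 8 proves the remaining main results.

## 2. Preliminaries on towers

We index towers by $\mathbb Z$, putting $Z_{-n}=f^n(Z_0)$. Call a tower *bad* if some invariant closed set contains some of its members but not all, and no member has a general type quotient.

Suppose that bad towers exist. Among all $K$, $X$ and polarized $f$, fix one for which $(r,N)$ is lexicographically minimal, where $r=\dim Z_n$. We may enlarge $K$, and we may pass to $f^a$ and $(Z_{an+b})_n$. So we may assume that $X$ is geometrically integral. By the Northcott property for canonical heights [Mor00], a backward orbit of $K$-points is periodic. Hence $r\ge1$.

We take limits along ultrafilters $\omega$ on the set of pairs $(n,t)\in\mathbb Z^2$. The index $t$ is first used in Section 6. On the compact space of ultrafilters, fix a weak limit as $t\to\infty$ of the uniform probability measures on $\{(0,t),\dots,(t,t)\}$. "Almost every $\omega$" refers to this measure, and "most indices" means a set of indices belonging to $\omega$. Almost surely $n\to\infty$ and $t-n\to\infty$ along $\omega$.

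The measure is invariant under the shift $\omega\mapsto\omega+1$ induced by $n\mapsto n+1$. We use two consequences.

- A bounded Borel function that is monotone under the shift is almost surely invariant.
- (Recurrence.) Almost every point of a Borel set returns to it infinitely often, in both time directions.

Since $k$ is countable, our conditions on $\omega$ involve countably many limits and are Borel. The *limit* of a sequence of subvarieties is the smallest closed set containing most of them. It is irreducible.

**Lemma 2.1.** *Let $M_0$ be a subvariety of the Chow variety of $s$-cycles of $X$. Suppose that its general member $V$ is a subvariety with $f(V)\in M_0$. Then $V\mapsto f(V)$ extends to an endomorphism $f_M$ of the normalization $M$ of $M_0$, polarized with the same $d$.*

*Proof.* The map is $V\mapsto d^{-s}f_*V$. It is a morphism on $M$ because push-forward is a morphism and multiplication of cycles by $d^s$ is finite and injective. The ample Chow bundle has degree $H^{s+1}\cdot W$ on a curve that sweeps out the cycle $W$. So $f_M^*$ multiplies its numerical class by $d$. Numerical polarization implies polarization [NZ10, Lemma 2.3]. ∎

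**Lemma 2.2.** *For almost every $\omega$ and every $b$, most $Z_n$ lie in no proper subvariety of $X$ of degree at most $b$.*

*Proof.* Let $s(\omega)$ be the least $s$ such that most $Z_n$ lie in $s$-dimensional subvarieties $V_n$ of bounded degree. By Bézout's theorem, for any given degree bound, $V_n$ is unique for most $n$. In particular it is defined over $K$. We have $s(\omega)\le s(\omega+1)$, so equality holds almost surely, and $f(V_{n+1})=V_n$ for most $n$.

By recurrence, the limit $M_0$ of the Chow points $V_n$ is the same at $\omega$ and $\omega+a$ for some $a>0$. Lemma 2.1 applies to $f^a$. For $m<n$ in a suitable infinite set of congruent indices, $f^{n-m}(V_n)$ is the support of a cycle in $M_0$, so it equals $V_m$ by uniqueness. We obtain a backward orbit of $K$-points of $M$, which is periodic. Thus a periodic $s$-dimensional subvariety contains an arithmetic progression of the $Z_n$. Minimality gives $s=N$. ∎

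It follows that the tower lifts through any equivariant birational morphism to $X$ from a polarized system: take strict transforms of the generic members and push them forward. So we may assume that $X$ is normal.

**Lemma 2.3.** *Let $\widetilde Z_n$ be a resolution of $Z_n$. For almost every $\omega$ and every $\epsilon>0$, the divisor $K_{\widetilde Z_n}+\epsilon H$ is pseudo-effective for most $n$.*

*Proof.* If this divisor is not pseudo-effective, then $Z_n$ is covered by rational curves of degree at most $2r/\epsilon$ [BDPW13, MM86].

Let $\Pi_b(Z_n)$ be the rational quotient by chains of free rational curves of degree at most $b$. It is defined over $K$. Its general fibers are rationally connected, of degree bounded in terms of $b$ and $r$ [Kol96, IV.4.13, V.2.9]. Let $s(\omega)$ be the fiber dimension for large $b$ and most $n$. We must show that $s=0$ almost surely.

The map $f$ sends general fibers of $\Pi_b(Z_{n+1})$ into fibers of $\Pi_{db}(Z_n)$. Hence $s$ is almost surely invariant, and fibers go onto fibers. Let $Z'_n$ be the closure of the set of general fibers in the Chow variety. By recurrence, the limit $M_0$ of the $Z'_n$ is the same at $\omega$ and at some $\omega+a$, and Lemma 2.1 applies to $f^a$.

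Rationally connected subvarieties of bounded degree form a bounded family. So their general points are joined by rational curves of degree at most some fixed $b'\geq b$. Take $m<n$ in a suitable infinite set of congruent indices on which $\Pi_b=\Pi_{b'}$. For general $V\in Z'_n$, the varieties $f^{n-m}(V)$ cover $Z_m$ and have bounded degree, so they are fibers of $\Pi_b(Z_m)$.

Thus these $Z'_n$ belong to a tower in $M$. It is bad, as one sees from the set of cycles supported in $Y$. Its dimension is $r-s$, so $s=0$. ∎

## 3. Unramified deck correspondences

In this section $(X,f)$ is as in Theorem D.

*Proof of Theorem D.* **Step 1: symmetries close to the identity.** Let $\widehat f$ be a lift of $f$ to the punctured affine cone, and let $g=\lim d^{-i}\log\|\widehat f^{\,i}\|$. The equilibrium measure $\mu$ is a multiple of $(dd^cg)^N$ and gives no mass to pluripolar sets.

Choose a ball in the smooth part of $U$ with positive mass, and a lift $\widehat\iota$ of its inclusion to the cone. The hypothesis gives infinitely many holomorphic maps $\eta_j$ on this ball, each satisfying $f^i\eta_j=f^i$ for some $i$. We can lift $\eta_j$ so that $\widehat f^{\,i}\widehat\eta_j=\widehat f^{\,i}\widehat\iota$. Then $g\circ\widehat\eta_j=g\circ\widehat\iota$, so the lifts form a normal family. A limit satisfies the same equation and therefore has generic rank $N$. After passing to a subsequence, $\eta_j^{-1}\eta_{j+1}\to\mathrm{id}$ near almost every point $o$ of the ball.

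Let $\Sigma$ be a divisor containing $\operatorname{Sing}X$, its preimage, and the critical locus. The Lyapunov exponents of $\mu$ are positive, and almost every backward orbit carries inverse branches on some ball with diameters tending to zero [BD99, Gue05]. By recurrence in the natural extension, we may choose $o\notin\bigcup_j f^j(\Sigma)$ and a small coordinate ball $B\ni o$ with the following property. For a set of backward orbits of $o$ of probability $p>0$, the inverse branches $\beta_j$ are defined on a fixed neighborhood of $\overline B$, and a subsequence converges there to the constant $o$. Fix one such branch $\beta$, of $f^m$ say, with $\beta(\overline B)\subset B$.

**Step 2: a finite-dimensional space of vector fields.** Let $\epsilon_i$ be the minimum of $\sup_B|\eta-\mathrm{id}|$ over the finitely many $\eta\ne\mathrm{id}$ on $B$ with $f^i\eta=f^i$. Then $\epsilon_i\to0$. If $\eta\neq\mathrm{id}$ solves this equation and is close to the identity near $\beta(\overline B)$, then $f^m\eta\beta$ is a solution on $B$. Hence
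$$\sup_{\beta(B)}|\eta-\mathrm{id}|\ge c\,\epsilon_i \tag{3.1}$$
for a fixed $c>0$.

Fix a nonprincipal ultrafilter on the integers $i$. Let $\Lambda$ be the set of bounded vector fields on $B$ that are locally uniform limits of $(\eta_i-\mathrm{id})/\epsilon_i$, where $f^i\eta_i=f^i$ and the domains of the $\eta_i$ exhaust $B$. Composition of maps makes $\Lambda$ an additive group, and $\beta^*\Lambda\subset\Lambda$. By (3.1), $\Lambda$ is discrete for the supremum norm. It is nonzero, by (3.1) applied to the minimizers.

The operator $\beta^*$ on bounded holomorphic fields is compact and injective. Split the space into invariant subspaces $E\oplus E'$, with $e=\dim_{\mathbb R}E<\infty$ and spectral radius less than $1/2$ on $E'$. Suppose that $\Lambda$ has $q$ independent elements. For large $R$, the pigeonhole principle gives $0\ne v\in\Lambda$ with $\|v\|\le CR$ and with $E$-component of norm at most $CR^{1-q/e}$. Apply $\beta^*$ to $v$ a total of $\lceil2\log_2R\rceil$ times. If $q$ is large, the result tends to zero as $R\to\infty$, contradicting discreteness. So the complex span $\mathfrak z$ of $\Lambda$ is finite-dimensional.

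Finitely many germs at $o$ that are limits of the same kind can be pulled back into $\Lambda$ by a suitable $\beta_j$. So these germs span a space of dimension at most $\dim\mathfrak z$, which must be $\mathfrak z$. Consequently
$$\beta'^*\mathfrak z=\mathfrak z\ \text{ at } o,\quad\text{for every local inverse }\beta'\text{ of an iterate with }\beta'(o)\in B. \tag{3.2}$$

**Step 3: analytic continuation.** Let $T$ be a smooth part of an irreducible linear curve section through $o$, and put $\Sigma_l=\bigcup_{j\le l}f^j(\Sigma)$. Consider an immersed disc through $o$ in $T\smallsetminus\Sigma_l$ that is at most two-to-one. By Bézout's theorem, $f^{-j}(T)\cap f(\Sigma)$ has at most $Cd^{(N-1)j}$ points. So a backward orbit of $o$ continues along the disc without meeting $\Sigma$, except with probability $Cd^{-l}$. Fix $l$ with $Cd^{-l}<p$.

Some orbit from Step 1 then continues along the disc. Its branches form a normal family, since suitable lifts satisfy $g\circ\widehat\beta_j=d^{-j}g\circ\widehat\iota$. A subsequence therefore converges to $o$ on the whole disc. The spaces $\beta_j^*\mathfrak z$ and (3.2) show that $\mathfrak z$ continues along simple arcs in $T\smallsetminus\Sigma_l$ and returns to itself along simple loops.

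Now let $T$ vary among the fibers of a general linear projection $X\dashrightarrow\mathbb P^{N-1}$ whose center contains $o$. Over a Zariski open set these punctured curves form a locally trivial fibration with section $o$. Thus $\mathfrak z$ extends to a local system of vector fields on a smooth Zariski open set $U'$. Replace $f$ with $f^m$. By analytic continuation, $f^*\mathfrak z=\mathfrak z$ on a Zariski open set.

**Step 4: the monodromy is virtually unipotent.** Fix any absolute value on $\mathbb C$. For a loop $\ell$ in $U'$, let $\tau(\ell)$ be the logarithm of the spectral radius of its monodromy.

Take a normal crossing compactification of $U'$ and a metric on its logarithmic tangent bundle. Then $U'$ has a Lipschitz deformation retraction onto a compact subset, and the metric is dominated by finitely many forms $|d\log u_a|$ with $u_a$ rational. Hence $\tau(\ell)\le C\sum_a\int_\ell|d\log u_a|$.

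For general $\ell$, the invariance of $\mathfrak z$ shows that the values of $\tau$ on the components of $f^{-i}(\ell)$ add up to $d^{Ni}\tau(\ell)$. Let $\kappa$ be the Fubini–Study form and $\kappa_i=f^{i*}\kappa$. Average over a tube of loops parallel to $\ell$, and apply Cauchy–Schwarz with $\chi_a=1+\log^2|u_a|$. This gives
$$d^{Ni}\tau(\ell)\le C\sum_a\Big(\int\chi_a^{-1}\sqrt{-1}\,d\log u_a\wedge\overline{d\log u_a}\wedge\kappa_i^{N-1}\Big)^{1/2}\Big(\int\chi_a\,\kappa_i^N\Big)^{1/2}.$$

The first integral is an average of degrees of fibers of $u_a$, so it is $O(d^{(N-1)i})$. The second is $O(i^2d^{Ni})$. Indeed, $\kappa_i\le C^i\kappa$ and small powers of $|u_a|^{\pm1}$ are integrable, so the region $\chi_a>C'i^2$ is negligible for large $C'$.

Thus $\tau(\ell)\le0$ for every $\ell$. Every eigenvalue of the monodromy has all its absolute values equal to $1$, so it is a root of unity. The finitely generated monodromy group is therefore virtually unipotent. In particular, the subsystem $\mathfrak z_0$ of fields with finite orbit is nonzero.

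**Step 5: extension.** Let $X'\to X$ be the minimal normal Galois cover trivializing $\mathfrak z_0$. Then $f$ lifts to $f'$, and $f'^*\mathfrak z_0=\mathfrak z_0$.

Let $D$ be the union of the prime divisors of $X'$ across which $\mathfrak z_0$ does not extend holomorphically. If the fields extend across a divisor, they are bounded near a general point of its image and extend there too. So $f'^{-1}(D)\subset D$. After iteration, comparison of degrees gives $f'^*D=dD$.

By Izumi's theorem [Izu85], a function vanishing to high enough order along $D$ lies in the integral closure of $I_D^2$. So a further iterate satisfies $\operatorname{dist}(f'(x),D)\le C\operatorname{dist}(x,D)^2$. A point at small distance $\rho$ from $D$ therefore has a preimage of order $O(\log|\log\rho|)$ at a fixed distance from $D$.

By invariance, the fields grow at most like a power of $|\log\rho|$, and so they extend. Thus $D=\emptyset$ and $\mathfrak z_0\subset\operatorname{Lie}\operatorname{Aut}^0(X')$.

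**Step 6: the group.** Let $G$ be the algebraic group generated by the flows of $\mathfrak z_0$. The Galois group normalizes it. The pairs $(g,g')$ with $f'g=g'f'$ form an algebraic group whose first projection is injective and whose second has finite kernel. This gives the isogeny $\phi$.

Let $G_1$ be a connected $\phi$-stable subgroup whose general orbits have dimension $s$. General orbit closures all have the same degree, so $f'^n$ maps a very general orbit to another with degree $d^{ns}$. If $G_1$ is unipotent or semisimple, then $\phi$ is bijective on it. The degree is then bounded by the number of components of a stabilizer, which forces $s=0$.

Hence $G$ is semiabelian. A faithful action of a semiabelian variety is generically free, so we also obtain
$$\deg(\phi|_{G_1})=d^{\dim G_1}. \tag{3.3}$$
∎

## 4. Preimages Question when a group acts

We return to the minimal bad tower.

**Proposition 4.1.** *The system $(X,f)$ does not satisfy the conclusion of Theorem D.*

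*Proof.* Suppose it does, and enlarge $K$ so that all the data are defined over it. Choose geometric components $Z'_n$ of $\pi^{-1}(Z_n)$ with $f'(Z'_{n+1})=Z'_n$.

After iterating and reindexing, we may assume that $Z_0\subset Y\ne X$, with $Y$ geometrically irreducible and $f(Y)=Y$. We may also assume that $Z'_0$ lies in a component $Y'$ of $\pi^{-1}(Y)$ with $f'(Y')=Y'$.

**Case 1: $GY'$ is not dense.** The open set $X^\circ\subset X'$ where the stabilizers are finite is totally invariant. By Lemma 2.2, every $Z_n$ meets $\pi(X^\circ)$.

By Lemma 2.1, the general varieties $\pi(\overline{Gx})$ are parametrized by a polarized system $M$ with $\dim M<N$. The universal family is birational to $X$. Lift the tower to this family and project it to $M$. The resulting tower is Zariski dense in $M$ and has no general type quotients.

For $n\le0$, a general point of its $n$-th member is a cycle meeting $Y\cap\pi(X^\circ)$. A general cycle of $M$ misses this set, because $\overline{Gx}\cap X^\circ=Gx$ and the components of $\pi^{-1}(Y)$ are conjugate. So the new tower is bad, contradicting minimality.

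**Case 2: $GY'$ is dense.** Let $S\subset G$ be the stabilizer of $Y'$, and let $c=\operatorname{codim}Y'$. Then $\phi(S)\subset S$ and $\dim G/S\ge c$.

The set $f'^{-n}(Y')$ has degree at most $d^{nc}\deg Y'$. It contains the distinct translates $gY'$ with $g\in\ker(\phi^n|_{G/S})$, and by (3.3) there are $d^{n\dim G/S}$ of them. So $\dim G/S=c$, and these translates exhaust $f'^{-n}(Y')$.

Write $Z'_n\subset g_nY'$ with $\phi^n(g_n)=1$. Since $\dim G/S=c$, a general point of $X'$ lies on boundedly many translates of $Y'$. The varieties $Z_n'$ are defined over extensions of bounded degree. Hence, for infinitely many $n$, the torsion points $g_n$ have bounded degree over $K$.

There are finitely many such torsion points, so a single power $\phi^{n_0}$ kills these $g_n$. Then $Z_{n-n_0}\subset Y$ for infinitely many $n$, contradicting Lemma 2.2. ∎

## 5. Canonical classes of a tower

For $n\ge0$ put $F_n=k(Z_n)$, inside an algebraic closure $\overline F$ of $F_0$. Let $W_n$ be the normalization of $Z_n$ and $H_n$ the pullback of $H$. Thus $H_n\sim_{\mathbb Q}d^{-n}H_0$.

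A *b-divisor* will mean a $\mathbb Q$-Cartier divisor on a normal projective model of a finite extension of $F_0$, identified with its pullbacks. Intersection numbers are divided by the degree of the extension.

There are a constant $c$ and divisors $D_n\in|cH_n|$ such that $W_{n+1}\to W_n$ is étale outside $D_n$. To see this, stratify $X$ so that $f$ is a topological covering over each stratum. Then take a hypersurface that contains the boundary of the stratum of the generic point of $Z_n$, but not $Z_n$.

Fix a rational $r$-form on $Z_0$ to define canonical divisors. For a normal finite cover $W$ of $W_0$, let $W^{\rm can}$ be the canonical model over $W$ of a resolution [BCHM10]. Let $\mathbf K_W$ be its canonical divisor.

**Lemma 5.1.** *Let $L$ be an ample Cartier divisor on $W$. Let $A$ be a b-divisor on a birational model of $W$, nef over $W$.*

1. *$\mathbf K_W+2rL$ is nef.*
2. *If the trace of $A$ on a resolution $\widetilde W$ is at most $K_{\widetilde W}$, then $A\le\mathbf K_W$.*
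3. *Suppose $A\le\mathbf K_W$. Let $E\subset W$ be a prime divisor and $a=\operatorname{ord}_E(\mathbf K_W-A)$. Then $A|_E\preceq(2a+1)(\mathbf K_W+2rL)|_E$.*

*Proof.* Part (1) follows from the cone theorem with its bound on lengths. Part (2) follows from the negativity lemma.

For (3), choose $\widetilde W$ on which the strict transform $\widetilde E$ is smooth. Let $\mathbf K'$ be the log canonical divisor of the log canonical model of $(\widetilde W,\frac12\widetilde E)$ over $W$. By (2),
$$A+2a\mathbf K'\le(2a+1)\mathbf K_W,$$
with equality along $E$. Restrict to $E$, and use that $\mathbf K'+2rL$ is nef. ∎

Write $\mathbf K_n=\mathbf K_{W_n}$, and let $\widehat{\mathbf K}_n$ belong to the Galois closure of $W_{n+1}\to W_n$. Then
$$\mathbf K_n\le\mathbf K_{n+1}\le\widehat{\mathbf K}_n\le\mathbf K_n+D_n. \tag{5.1}$$
These inequalities follow from the ramification formula and Lemma 5.1(2). For the last one, note that $\widehat{\mathbf K}_n$ descends to a model of $W_n$, and that ramification adds less than $1$ to each coefficient, only over $D_n$.

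Put $A_n=\mathbf K_n+c_1H_n$ with $c_1\ge\max(2r+2,2c)$. Then $A_n-H_n$ is nef, and
$$A_{n+1}\preceq A_n,\qquad A_n\preceq A_j+c_1H_n\quad(j\ge n).$$
So the numbers $A_n^aH_0^{r-a}$ decrease to limits, with error $O(d^{-n})$. Let $\nu$ be the largest $a$ for which the limit is positive. If $\nu=r$, Siu's inequality makes $\mathbf K_n$ big for large $n$, which is excluded. So we can define curve classes
$$\gamma_n=A_n^\nu H_0^{r-1-\nu},\qquad\text{with}\quad H_0\cdot\gamma_n\asymp1,\quad A_n\cdot\gamma_n=O(d^{-n}).$$
By Lemma 2.3, for almost every $\omega$ and each $i$,
$$\lim_\omega d^n(\mathbf K_{n+i}-\mathbf K_n)\cdot\gamma_{n+i}\le Cd^{-i}. \tag{5.2}$$

For a divisor $E$ on a finite cover, write $\gamma_n(E)$ for the intersection of $\gamma_n$ with its strict transform.

**Lemma 5.2.**

1. *Let $E\subset W_t$ be a prime divisor, with images $E_j\subset W_j$. For $n\le t$ we have $\gamma_t(E)\le C^a\gamma_n(E)$, where $a=\sum_{n\le j<t}\operatorname{ord}_{E_j}D_j$.*
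2. *Let $E\subset W_{n+i}$ be a reduced divisor contained in a member of $|bH_n|$, with ramification indices over $W_n$ at most $b$. Then $\gamma_n(E)\le C\gamma_{n+i}(E)+Cd^{-2n}$, where $C$ does not depend on $n$ or $i$.*

*Proof.* (1) Put $a_j=\operatorname{ord}_{E_j}D_j$. If $a_j=0$, then (5.1) gives $A_{j+1}\preceq A_j$ on $E_{j+1}$.

If $a_j>0$, apply Lemma 5.1(3) twice: on the Galois closure with $A=\mathbf K_{j+1}$, and on $W_j$ with $A=\widehat{\mathbf K}_j-D_j$. The coefficients involved are at most $C$ and $a_j$ respectively. We get $A_{j+1}\preceq Ca_jA_j$ on $E_{j+1}$. Now use the monotonicity of intersection numbers of nef classes.

(2) Lemma 5.1(3) with $A=\mathbf K_n$ gives $A_n\preceq2bA_{n+i}+c_1H_n$ on each component of $E$. Expand the $\nu$-th power. Since $E\preceq bH_n$, the terms containing $H_n$ contribute $O(d^{-2n})$. ∎

## 6. Transversality

Fix an index $(n,t)$. Consider the valuations $v$ of $\overline F$ that extend $\operatorname{ord}_E$ for a prime divisor $E$ of $W_t^{\rm can}$. Give the set of extensions of $\operatorname{ord}_E$ mass $d^n\gamma_t(E)$, distributed invariantly under $\operatorname{Gal}(\overline F/F_t)$. Then $\int v(D)=d^nD\cdot\gamma_t$ for every b-divisor $D$.

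Take ultraproducts along $\omega$. We obtain a field $\mathbb F$ and a set of valuations on it with a Loeb measure $\lambda$ [Loe75]. This is the countably additive extension of the limit of the masses. A set of finite measure can be approximated from inside by ultraproducts of sets.

The generic points of the $Z_{n+j}$ define points $x_j\in X(\mathbb F)$ with $f(x_{j+1})=x_j$. By Lemma 2.2, they are generic even over the ultrapower of $k$. Shifting $\omega$ shifts $j$ and multiplies $\lambda$ by $d$. Put
$$h(D)=\lim_\omega\int v(D),\qquad h(a)=\lim_\omega\int(-v(a))_+,$$
$$\delta(\Phi)=\lim_{b\to\infty}\lim_\omega\int(\Phi-b)_+ .$$
The functional $\delta$ records the mass carried by unbounded multiplicities. On nonnegative functions it is monotone and homogeneous. It is also additive, since
$$(\Phi+\Psi-2b)_+\le(\Phi-b)_++(\Psi-b)_+\le(\Phi+\Psi-b)_+.$$

Choose a finite linear projection $Z_t\to\mathbb P^r$, and let $\partial_1,\dots,\partial_r$ be the derivations for its affine coordinates. Let $S$ be the sum of the ramification divisor of $W_t^{\rm can}\to\mathbb P^r$ and the pullback of the hyperplane at infinity. It contains all divisors exceptional over $W_t$. Since $S\preceq A_t$, we have $h(S)=0$.

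For a monomial $\Delta$ of order $q$ in these derivations,
$$v(\Delta a)\ge v(a)-q(1+v(S)). \tag{6.1}$$
If $v(S)=0$ and $v$ is unramified in $F_t(a)/F_t$, then $v(a)\ge0$ implies $v(\Delta a)\ge0$.

Fix a finite linear projection $p\colon X\to\mathbb P^N$.

**Proposition 6.1.** *For each $\epsilon>0$ there is $c(\omega,\epsilon)$ such that every reduced hypersurface $D\subset\mathbb P^N$ of degree $b$ satisfies*
$$\lambda\{v\mid v(p(x_0)^*D)\ge2\}\le\epsilon b+c(\omega,\epsilon).$$

*Proof.* Let $k'=k(\alpha_1,\dots,\alpha_r)$ be purely transcendental, and put $\partial=\sum\alpha_a\partial_a$. If $v(S)=0$, then $\partial$ preserves the valuation ring of $v$ on $F_t(\alpha)$ and lowers every positive value by exactly one.

Let $y$ be the affine coordinates of $p(x_0)$. The transcendence degree of $k'(y,\dots,\partial^{j+1}y)$ over $k'(y,\dots,\partial^jy)$ is eventually constant. Differentiating minimal polynomials, we see that a localization of the differential algebra generated by $y$ is a polynomial ring
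$$\mathcal A=B[w^{(1)},w^{(2)},\dots].$$
Here $B\ni y,\partial y$ is a finitely generated domain, smooth over $k'[y]$. The $w^{(j)}$ are tuples with $\partial w^{(j)}=w^{(j+1)}$, and $\partial B$ has degree at most one in $w^{(1)}$. Outside a set of finite measure independent of $D$, we have $v(S)=0$ and $v\ge0$ on $\mathcal A$. We consider only these $v$.

Let $u\in k[y]$ define $D$. If $v(u)\ge2$, the center of $v$ contains a minimal prime $\mathfrak q\subset B$ over $(u,\partial u)$.

Suppose that $\mathfrak q$ has height one. By smoothness, $u$ generates it generically, so $\partial\mathfrak q\subset\mathfrak q\mathcal A$. Differentiating a generator of $\mathfrak q$ of least value gives a contradiction.

So $v$ is positive on the intersection $I$ of the minimal primes of height two. Let $e=\dim B$, and filter $B$ by degree in its generators. By Bézout's theorem and the Hilbert function bound for reduced equidimensional varieties [Cha89],
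$$\dim B_{\le m}/(I\cap B_{\le m})\le Cb^2m^{e-2},\qquad\dim B_{\le m}\ge m^e/C.$$

Fix $l$. Let $\partial'$ agree with $\partial$, except that $\partial'w^{(j)}=0$ for $j\ge l$. We seek a nonzero
$$s\in B_{\le m}\otimes k'[w^{(1)},\dots,w^{(l)}]_{\le a}\quad\text{with}\quad\partial'^js\in I\mathcal A\ \ (0\le j<l).$$
Choose $a=a(l)$ so large that raising $a$ by $l$ at most doubles the dimension $n_a$ of the second factor. There are at least $n_am^e/C$ unknowns and at most $Cn_alb^2(m+Cl)^{e-2}$ linear conditions. So $s$ exists with $m=C(b\sqrt l+l)$.

In $\mathcal A[z]/(z^l)$, the conditions say that $s$ lies in the ideal generated by $\exp(-z\partial')I$. This equals $\exp(-z\partial)I$, because the first $l$ powers of $\partial$ and $\partial'$ agree on $B$. Hence $\partial^js\in I\mathcal A$ for $j<l$, and so $v(s)\ge l$.

Finally $h(s)\le Cm+C_l$, with $C$ independent of $l$. By the product formula, our set has measure at most $Cb/\sqrt l+C'_l$. Take $l$ large. ∎

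From now on, all statements are for almost every $\omega$.

**Corollary 6.2.** *For almost every $v$ that is nontrivial on $k(x_0)$, we have $v|_{k(x_j)}=m_j\operatorname{ord}_{P_j}$, with prime divisors $P_j\subset X$ and positive integers $m_j$. Moreover $m_j=1$ for large $j$, and $\int(m_j-1)\,d\lambda\le Cd^{-j}$.*

*Proof.* By recurrence, $c(\omega+j,\epsilon)$ is bounded for infinitely many $j$. So if $D^{(j)}$ are reduced hypersurfaces of degree $O(d^j)$, then
$$\liminf_j\lambda\{v(p(x_j)^*D^{(j)})\ge2\}=0.$$

If $Z\subset X$ has codimension two, then $p(f^{-j}Z)$ lies in the singular locus of such a hypersurface. To construct it, use two general divisors through $Z$. Thus almost no $v$ is centered in $Z$, and there are countably many $Z$.

Taking $D^{(j)}=p(f^{-j}P_0)$ gives $m_j=1$ for large $j$. Finally, $m_{j-1}-m_j$ is the value of $v$ on the ramification divisor of $f$ at $x_j$. Its integral is $O(d^{-j})$, and we sum over $j$. ∎

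**Proposition 6.3.** *For each $i_0$, almost no $v$ lies over a branch divisor of $W_{n+i_0}\to W_n$.*

*Proof.* Suppose that these $v$ have positive measure. They are centered in a fixed divisor of $X$. Shrinking the set, we may assume that they have the same $P_0$, that $v(S)=0$, and that $\sum_{n\le j<t}v(D_j)$ is bounded. The last condition is possible because this sum has bounded integral.

The divisor $P_0$ is not totally invariant under an iterate. Otherwise degrees would give $m_j=m_0d^{-j}$ for infinitely many $j$, contradicting Corollary 6.2.

Fix $i\ge i_0$. By Lemma 5.2(1), for most indices there is a set $\mathcal E$ of branch divisors in $W_n$ with $\gamma_n(\mathcal E)\ge\epsilon_0d^{-n}$, where $\epsilon_0>0$ is independent of $i$. They map into $P_0$. By Corollary 6.2, we may assume that their generic points avoid any prescribed subset of codimension two. So $f^i$ has the local form $(z_1^e,z_2,\dots,z_N)$ above them.

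Give a prime divisor $E\subset W_{n+i}$ over $\mathcal E$ the weight $m(E)\gamma_n(E)$, where $m(E)$ is its ramification index over $W_n$. The weights add up to $\gamma_n(\mathcal E)$. The ramified $E$ carry at least a proportion $1/\deg f^{i_0}$ of the total.

Let $P'_j\subset f^{-j}(P_0)$ be the prime divisor containing the image of $E$ at level $n+j$. Let $e_j$ be the ramification index of $f^j$ along it. Then $m(E)\le e_i$. The image $E_j\subset W_{n+j}$ meets $P'_j$ with multiplicity at least $m(E_j)/e_j$.

Hence the $E$ for which $P'_j$ is periodic have total weight at most $Ce_jd^{-n-j}$. Here $e_jd^{-j}\to0$ along the cycle, since the cycle is not totally invariant. Fix $j$ so large that these $E$ carry less than half of the ramified weight. For the other $E$, the divisors $P'_j,P'_{j+1},\dots$ are distinct. Only finitely many divisors are critical, so $m(E)$ is bounded independently of $i$.

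Lemma 5.2(2) now shows that the ramification divisor of $W_{n+i}\to W_n$ has $\gamma_{n+i}$-degree at least $\epsilon_1d^{-n}$, with $\epsilon_1>0$ independent of $i$. This contradicts (5.2) for large $i$. ∎

Let $\mathcal L$ be the algebraic closure of $k(x_0)$ in $\mathbb F$. Let $\mathcal L^{\rm ur}$ be the subfield of elements $a$ for which almost every $v$ is unramified in $F_t(a)/F_t$.

A *conjugate sequence* $(x'_j)$ is obtained from $(x_j)$ by applying, at each index, an automorphism of $\overline F$ over $F_{n-i}$, for a fixed $i\in\mathbb Z$. Thus $x'_{-i}=x_{-i}$. By Proposition 6.3, every $x'_j$ is defined over $\mathcal L^{\rm ur}$.

**Proposition 6.4.** *For a conjugate sequence and $u\in k(X)^\times$, we have $\delta\big(|v(u(x_j))-v(u(x'_j))|\big)=0$.*

*Proof.* After shifting, we may assume $x'_0=x_0$ and $j>0$. Put $R_m=H^0(X,mH)$ and $\ell_m=\dim R_m$. For a generic point $x\in X(\mathcal L^{\rm ur})$, the valuation $v$ filters $R_m$ by order of vanishing at $x$. Let $\Phi_m(x)$ be the sum of the jumping numbers, divided by $m\ell_m$.

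Form a nonzero generalized Wronskian of a basis of $R_m$, choosing the monomials in $\partial_1,\dots,\partial_r$ greedily by increasing order. It is a rational section of $m\ell_m\,x^*H$, independent of the basis up to a constant. By (6.1), its value at $v$ is at least $m\ell_m\Phi_m(x)-\ell_m^2(1+v(S))$. It is regular outside $S$ and the ramified valuations. Therefore
$$\delta(\Phi_m(x))\le h(x^*H). \tag{6.2}$$

Put $\theta(\omega)=\limsup_m\delta(\Phi_m(x_0))$. Let $\Phi^{\min}_m$ be defined by the intersection of the filtrations at $x_j$ and $x'_j$. Choose sections $b_1,\dots,b_{d^{Nj}}\in R_a$ that are independent over $f^{j*}k(X)$, and put $m'=d^jm+a$. The subspace $\bigoplus b_l\,f^{j*}R_m$ has dimension $(1-o(1))\ell_{m'}$. Hence
$$\Phi_{m'}(x_j)\ge\Phi^{\min}_{m'}\ge(1-o(1))\,d^{-j}\Phi_m(x_0).$$
Thus $\theta(\omega+j)\ge\theta(\omega)$, and equality holds almost surely. It follows that $\delta(\Phi_{m'}(x_j)-\Phi_{m'}^{\min})\to0$ along a sequence of $m'$.

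Let $s\in R_b$ be nonzero, and write $v(s),v'(s)$ for its orders at $x_j,x'_j$. Write $m'=qb+m_1$ with $m_1\sim\epsilon m'$. The difference of the sums of jumping numbers of two nested filtrations can only decrease on passing to a subspace. Applying this to $s^qR_{m_1}\subset R_{m'}$ gives
$$q\ell_{m_1}(v(s)-v'(s))_+\le m'\ell_{m'}\big(\Phi_{m'}(x_j)-\Phi^{\min}_{m'}\big)+m_1\ell_{m_1}\Phi_{m_1}(x'_j).$$
Apply $\delta$ and (6.2), and let $m'\to\infty$ and then $\epsilon\to0$. We get $\delta((v(s)-v'(s))_+)=0$.

Finally, choose $s^\sharp\neq 0$ such that $ss^\sharp$ is a pullback by $f^j$. Then $v'(s)-v(s)=v(s^\sharp)-v'(s^\sharp)$, which gives the opposite bound. ∎

## 7. Ramification of conjugate points

Let $\mathcal K=\{a\in\mathcal L\mid h(a)=0\}$. This is an algebraically closed proper subfield of $\mathcal L$.

**Lemma 7.1.** *Let $u_1,\dots,u_{N+1}\in\mathcal L^{\rm ur}$ be nonzero, with $v(u_a)=0$ for almost every $v$. Then a nontrivial monomial in them lies in $\mathcal K$.*

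*Proof.* The $u_a$ are algebraically dependent. Take a shortest relation $t_0=t_1+\dots+t_q$ among constant multiples of distinct monomials. By (6.1), every $\Delta t_a/t_a$ has height zero. A generalized Wronskian of $t_1,\dots,t_q$ is nonzero. Cramer's rule expresses $t_1/t_0$ through these quotients, so it has height zero. ∎

Call a valuation $w$ of $\mathcal L$ *divisorial* if it is centered on a prime divisor of $X$ at $x_0$. For a conjugate sequence, let $m_j,m'_j>0$ generate its value groups on $k(x_j)$ and $k(x'_j)$.

The group $\operatorname{Cl}(X_K)$ is finitely generated, by the Mordell–Weil and Néron–Severi theorems. Since $f_*f^*=\deg f$, the map $f^*$ is bijective on $\operatorname{Cl}(X_K)\otimes\mathbb Q$. Suppose $x'_{-i}=x_{-i}$. We can write the ramification divisor of $f^{i+j}$ as a pullback by $f^{i+j}$ plus $\operatorname{div}u_j$, with $u_j\in K(X)^\times\otimes\mathbb Q$. Define
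$$J_j=u_j(x_j)/u_j(x'_j).$$
This is the Jacobian of the correspondence $x_j\mapsto x'_j$. For divisorial $w$, the ramification divisor has value $m_{-i}-m_j$ at $x_j$. Hence
$$w(J_j)=m'_j-m_j. \tag{7.1}$$

For almost every $v$ that is nontrivial on $\mathcal L$, the number $m'_j$ is a positive integer, by Proposition 6.3. So Corollary 6.2 and Proposition 6.4 give
$$h(J_j)=\int(m_j-m'_j)_+\,d\lambda\le Cd^{-j}. \tag{7.2}$$

We now use b-divisors on finite extensions of $k(x_0)$, and write $H$ for $x_0^*H$. Let $Q_j$ be the polar b-divisor of $J_j$; it is nef. By (7.1), the zeros and poles of $J_{j+1}/J_j$ are bounded by the ramification divisor of $f$ at $x_{j+1}$ and $x'_{j+1}$. Therefore
$$\pm(Q_{j+1}-Q_j)\preceq Cd^{-j}H,\qquad Q_j\preceq Cd^{i}H. \tag{7.3}$$

**Lemma 7.2.** *For each $\epsilon>0$ there is a finite extension $L_\epsilon\subset\mathcal L^{\rm ur}$ of $k(x_0)$ with the following property. For every conjugate sequence with $x'_{-i}=x_{-i}$ and every $\sigma\in\operatorname{Gal}(\mathcal L/L_\epsilon)$,*
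$$\limsup_j h(\sigma J_j)\le\epsilon d^{i}.$$

*Proof.* Consider finite sums of sequences $(Q_j)$. By (7.3), their intersection numbers converge, and we denote the limits without the index $j$. Choose such a sum $Q^0$ for which the largest $a$ with $(Q^0)^aH^{N-a}>0$ is maximal, and call this exponent $\nu'$. We have $\nu'<N$, since otherwise Siu's inequality contradicts (7.2).

Let $Q$ be any of our sequences, scaled so that $Q_j\preceq H$. Maximality gives $(Q^0)^aQH^{N-a-1}=0$ for $a\ge\nu'$. For $b\ge1$ and $0<\epsilon\le1$, it follows that
$$(bQ^0+\epsilon H)^N\ge b^{\nu'}\epsilon^{N-\nu'}/C,\qquad(bQ^0+\epsilon H)^{N-1}Q\le Cb^{\nu'-1}\epsilon^{N-\nu'}.$$
By Siu's inequality, there is $b$, independent of $Q$ and $\epsilon$, such that $Q_j\preceq bQ_j^0+\epsilon H$ for large $j$.

Choose $j_0$, depending only on $\epsilon$, such that $h(Q^0_{j_0})\le\epsilon$ and $Q_j^0\preceq Q^0_{j_0}+\epsilon H$ for $j\geq j_0$. Let $L_\epsilon$ be a field of definition of $Q^0_{j_0}$. Then $h(\sigma Q_j)\le C\epsilon$ for large $j$. Undo the scaling using (7.3), and rename $\epsilon$. ∎

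**Proposition 7.3.** *There is a divisor $D^*\subset X$ with the following property. Let $w$ be divisorial and ramified in $k(x_0,x'_0)/k(x_0)$, for some conjugate sequence. If its center is not in $D^*$, then $w$ is nontrivial on $\mathcal K$.*

*Proof.* **Step 1: the divisor $D^*$.** Let $P,P'$ be the centers of $w$ at $x_0,x'_0$. We have $f^i(P)=f^i(P')$. Since $w$ is ramified, $f^a(P')$ is a critical divisor $R_2$ for some $0\le a<i$.

Suppose that $P$ is postcritical, say $P=f^b(R_1)$ with $R_1$ critical and $b\geq1$. Then $f^{i+b}(R_1)=f^{i-a}(R_2)$. If $R_1$ is not preperiodic, this determines $a+b$ from $R_1$ and $R_2$. So only finitely many postcritical $P$ occur. Let $D^*$ be their union.

If $P\not\subset D^*$, then $P$ is not postcritical. It is not periodic either, since its forward orbit meets that of $R_2$.

**Step 2: divisors of measure zero.** Suppose that, on a set of $\omega$ of positive measure, some such $w$ is trivial on $\mathcal K$. Record the following data:

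- the integer $i$ and the deck correspondence $\Gamma$ with generic point $(x_0,x_0')$;
- the center $E$ of $w$ on the normalization of $\Gamma$, lying over $P\not\subset D^*$;
- a rational $\epsilon_0>0$ such that each prime divisor over $P$, on the Galois closure $X^\sharp$ of $\Gamma\to X$, carries $\lambda$-measure either $0$ or at least $\epsilon_0$.

There are countably many possible data. By recurrence, we can fix $\omega$ for which the same data occur at $\omega+l$ for infinitely many $l>0$. Denote the corresponding valuations by $w_l$ and the copies of $k(X^\sharp)$ by $L_l^\sharp\supset k(x_l)$.

Let $e_1>1$ and $e_2$ be the ramification indices of the two projections along $E$. They are coprime by Abhyankar's lemma. Consider any valuation centered on $E$ at level $l$. As $P$ is not postcritical, $m_j=m_l$ for $j\ge l$, while $m'_j/m_j=e_2/(e_1q)$ for an integer $q\geq 1$. By (7.1),
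$$|w(J_j)|\ge c\,m_l\qquad(j\ge l),$$
with $c>0$ depending only on $e_1,e_2$.

Let $\sigma$ fix $L_\epsilon(x_l)$. By Lemma 7.2, the valuations $v$ for which $v\circ\sigma$ is centered on $E$ have measure at most $2\epsilon d^{i-l}/c$. Fix $\epsilon$ with $2\epsilon d^i/c<\epsilon_0$. Then this measure is zero.

Put $L_l=L_\epsilon(x_l)\cap L_l^\sharp$. Let $B_l$ be the center of $w_l$ on the normalization of $X$ in $L_l$. Our automorphisms $\sigma$ act transitively on the divisors of $X^\sharp$ above $B_l$. Hence almost no $v$ is centered on $B_l$.

**Step 3: descent to one cover.** Let $k(x_\infty)=\bigcup_l k(x_l)$. The degree $[L_\epsilon(x_l):k(x_l)]$ is eventually constant. So, for large $l$, an intermediate field of this extension is determined by its compositum with $k(x_\infty)$. There are finitely many such composita.

Passing to a subsequence, we may assume that $L_{l'}=L_l(x_{l'})$ for $l<l'$. We may also assume that all $L_l$ correspond to one intermediate cover $X^\flat$ of $X^\sharp\to X$. The inclusions $L_l\subset L_{l'}$ are then endomorphisms of $X^\flat$ lifting $f^{l'-l}$.

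Periodic points are Zariski dense [Fak03], so there is one over which $X^\flat$ is étale. Enlarge $K$ so that $X^\flat$, its divisors over $P$, this point and its fiber are defined over $K$. Take the $l$ congruent modulo the period. A lift is determined by its value at one point of this fiber, so all our endomorphisms are defined over $K$.

Take more than $N+\operatorname{rank}\operatorname{Cl}(X^\flat_K)$ of the divisors $B_l$, and pull them back to the last level. They have no common components, because $P$ is not periodic. We obtain $N+1$ functions in $\mathcal L^{\rm ur}$ whose divisors are independent linear combinations of these pullbacks.

By Step 2 and Corollary 6.2, Lemma 7.1 applies to these functions. It gives $u\in\mathcal K$ whose divisor is a nonzero such combination. Then $w_l(u)\ne0$ for some $l$, a contradiction. ∎

## 8. Preimages Question for polarized endomorphisms

*Proof of Theorem A.* We show that the minimal bad tower satisfies the hypothesis of Theorem D. This contradicts Proposition 4.1.

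**Step 1: the field $\mathcal K$ comes from a fibration.** Choose $\omega$, among the almost sure ones, where $\operatorname{trdeg}_k\mathcal K$ attains its essential supremum. Let $V_j$ be the Zariski closure of $x_j$ over $\mathcal K$, and let $y_j$ be its Chow point.

By recurrence, $y_0$ and $y_a$ have the same closure over $k$ for some $a>0$. Lemma 2.1 gives a polarized system $(M,f_M)$ for $f^a$, with polarization $H_M$. Since $\dim V_0=N-\operatorname{trdeg}\mathcal K$, we have $\dim M=\operatorname{trdeg}\mathcal K$. The universal family $\widetilde X\subset X\times M$ is generically finite over $X$.

At most indices, $y_0$ lifts the generic point of $Z_n$ to $\widetilde X(\overline F)$, and $d^n\,y_0^*H_M\cdot\gamma_t\to0$ along $\omega$. Push these lifts forward by $f^a\times f_M$. This preserves the normalized height.

Infinitely many $Z_m$ in the relevant residue class modulo $a$ have only finitely many lifts, so the choices stabilize along $\omega$. We obtain compatible points $\upsilon_m\in M(\overline F)$ for $m$ in this class. Since $A_t$ decreases,
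$$\lim_{t\to\infty}\upsilon_m^*H_M\cdot\gamma_t=0.$$

Let $\mathcal Y\subset\overline F$ be the algebraic closure of $k(\upsilon_m)$, which does not depend on $m$. We have $\mathcal Y\ne\overline F$, because otherwise $\upsilon_m^*H_M$ would be big.

Now let $\omega$ be almost any ultrafilter for which $n$ lies in our residue class, and let $y$ be the point defined by the $\upsilon_n$. Then $(x_0,y)$ is generic in $\widetilde X$, and $k(y)\subset\mathcal K$. By the choice of the supremum, $\mathcal K$ is algebraic over $k(y)$.

**Step 2: many conjugates fix $y$.** Let $T_n$ be the closure over $\mathcal Y$ of the generic point of $Z_n$. It has dimension $s\ge1$. Put $q_n=[\mathcal YF_{n+1}:\mathcal YF_n]\le\deg f$. Then
$$d^s\deg T_{n+1}=q_n\deg T_n,$$
so $q_0\cdots q_{n-1}\ge d^{sn}/\deg T_0$. Hence $q_n>1$ on a set of positive lower density.

By recurrence, we may choose $\omega$ such that infinitely many $i>0$ satisfy $q_{n-i}>1$ for most indices. Automorphisms over the fields $\mathcal YF_{n-i}$ then give infinitely many conjugates $x'_0$, each with $(x'_0,y)$ generic in $\widetilde X$. The pairs $(x_0,x'_0)$ are generic points of infinitely many deck correspondences.

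**Step 3: their branch divisors.** Let $w$ be divisorial and ramified in $k(x_0,x'_0)/k(x_0)$, with center outside $D^*$. By Proposition 7.3, $w$ is nontrivial on $k(y)$.

Consider the normalization of $X$ in $k(\widetilde X)$. Along all but finitely many of its prime divisors, it is unramified over $X$ and generically smooth over $M$. Call the remaining divisors exceptional.

Suppose that neither $(x_0,y)$ nor $(x'_0,y)$ centers $w$ on an exceptional divisor. Then $w$ has the same value group on $k(x_0)$, $k(y)$ and $k(x'_0)$. By Abhyankar's lemma it is unramified, a contradiction.

So $w|_{k(y)}$ is centered in a fixed proper closed subset of $M$, determined by the exceptional divisors. This leaves finitely many possible centers on $X$. By purity of the branch locus, all our correspondences are étale over one dense open subset of $X$, as required. ∎

*Proof of Theorem B.* Let $\Sigma_n$ be the set of $K$-points that first enter $Y$ at time $n$. We have $f(\Sigma_{n+1})\subset\Sigma_n$. If PIQ fails, all these sets are nonempty.

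For fixed $n$, the Zariski closures of $f^m(\Sigma_{n+m})$ decrease with $m$. They stabilize to a nonempty closed set $X_n$, and $f(X_{n+1})=X_n$. Choose irreducible components $Z_n\subset X_n$ with $f(Z_{n+1})=Z_n$.

Points of $\Sigma_n$ are dense in $Z_n$. So $Z_n$ is geometrically integral, $Z_0\subset Y$, and $Z_1\not\subset Y$. By Theorem A, some $Z_n$ dominates a positive-dimensional variety $V$ of general type over a finite extension of $K$. Its rational points are dense, and $\dim V\le\dim Z_0\le\dim Y$. Faltings' theorem over finitely generated fields [FW84] gives $\dim V\ge2$. ∎

*Proof of Corollary C.* As in [MS23, Section 2], a point of degree $e'\le e$ gives a $K$-point of the symmetric power $X^{(e')}$. The induced endomorphism is polarized, and the cycles supported in $Y$ form an invariant closed set. Theorem B applied to these finitely many systems gives the first assertion. The second is the first for $f\times f$ and the diagonal. ∎
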